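\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\B{\mathcal{B}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\hgt}{ht}

\title[Non-symplectic reductions]{Symplectic homeomorphisms, coisotropic submanifolds, and non-symplectic reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A symplectic homeomorphism that carries one coisotropic submanifold to another induces a homeomorphism between the reduced spaces. Humili\`ere, Leclercq and Seyfaddini asked whether this induced map is again a symplectic homeomorphism. We show that it need not be, already for a standard hypersurface in a torus of large dimension, and that for noncompact hypersurfaces the two reduced spaces need not even be symplectomorphic. The same example shows that being a $C^0$-limit of symplectic diffeomorphisms is not a local property, and that $h\times\id_{\R^2}$ can have this property when $h$ does not.
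\end{abstract}
\maketitle

\section{Introduction, definitions and basic estimates}\label{intro}

Let $(M,\omega)$ be a symplectic manifold. As in \cite{U}, a homeomorphism of $M$ is called \emph{symplectic} if it is a limit, in the compact-open topology, of symplectic diffeomorphisms of $M$. Humili\`ere, Leclercq and Seyfaddini \cite{HLS1} proved that if a symplectic homeomorphism $\psi$ takes a coisotropic submanifold $N$ to a smooth submanifold, then $\psi(N)$ is coisotropic and $\psi$ takes characteristic leaves to characteristic leaves. Hypersurfaces had been treated by Opshtein \cite{Op}, and Usher \cite{U} later gave a short proof based on his notion of local rigidity. When the leaf spaces of $N$ and $\psi(N)$ are manifolds they are symplectic, and $\psi$ induces a homeomorphism between them, called its \emph{reduction}.

If $\psi$ is a diffeomorphism then its reduction is symplectic, and it is asked in \cite{HLS2} whether this remains true for homeomorphisms. There is evidence in favor. For standard coisotropic subtori of a torus the reduction preserves spectral invariants \cite{HLS2}, and for hypersurfaces it has the non-squeezing property \cite{BO}. In this paper we show (in Theorem \ref{main} and Corollary \ref{red}) that the answer is negative, by an example to which both of those results apply. We also find that the symplectomorphism type of the reduced space is not invariant under symplectic homeomorphisms, that the global definition of a symplectic homeomorphism given above differs from the local one, and (in Corollary \ref{stab}) that a factor $\id_{\R^2}$ cannot be cancelled from a symplectic homeomorphism.

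The example is the suspension of a compactly supported loop of homeomorphisms of $\R^{2n}$ whose continuous Hamiltonian has nonzero integral. The suspension pushes volume across a hypersurface while fixing a Lagrangian torus, in a way that no limit of symplectic diffeomorphisms can. After multiplying by a two-torus, the volume can be returned by a second loop supported away from the coisotropic submanifold, and we show that no other obstruction remains. Both loops come from an estimate for the Hofer norm, Proposition \ref{hofer}. Its proof occupies Section \ref{thin} and is the only place where the dimension needs to be large.

We now fix notation. Tori are $T^k=\R^k/\Z^k$, with the flat metric and, for even $k$, the standard symplectic form. The ball of radius $r$ about the origin is $B(r)$. Hamiltonian vector fields are defined by $\omega(\cdot,X_H)=dH$, and $\phi_H^t$ is the flow of $H$. By a \emph{path} we mean a smooth path $\{\phi_t\}$ of compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$ or $\R^{2n}\times T^2$, not necessarily starting at the identity, generated by a compactly supported function $H$. Its \emph{length} and its \emph{size} are
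\[ \int\max|H_t|\,dt\qquad\text{and}\qquad\sup_{t,y}\,\mathrm{dist}(\phi_t(y),y).\]
The size of a single map is that of the constant path. Length is subadditive under pointwise products, and is unchanged by inversion and by composition with fixed maps on either side. A path of length less than $a$ can be parametrized by $[0,1]$ so that $|H|<a$ and $H_t=0$ for $t$ near $0$ and $1$.

For a subset $A$, let $\|\phi\|_A$ be the infimal length of a path from the identity to $\phi$ whose Hamiltonian is supported in $A$. On $\R^{2n}$ the Calabi homomorphism $\Cal(\phi_H^1)=\int_0^1\int H_t\,d\!\vol\,dt$ is well defined and conjugation invariant \cite[Section 10.3]{MS}, and $|\Cal(\phi)|\leq\vol(A)\|\phi\|_A$. Conjugation by a dilation with ratio $r$ multiplies lengths by $r^2$ and $\Cal$ by $r^{2n+2}$.

The following lemma collects familiar devices. Part (iii) is a commutator trick of the kind used in \cite{EP}, and parts (ii) and (iv) are forms of Sikorav's trick (\cite{Si2}, \cite[Section 5.6]{HZ}).

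\begin{lemma}\label{basic}\hfill
\begin{itemize}
\item[(i)] Let $\phi$ have size at most $D$, where $D<\frac12$ in the case of $\R^{2n}\times T^2$. The conjugates of $\phi$ by the translations through $se$, $0\leq s\leq1$, form a path of length at most $D|e|$.
\item[(ii)] Let $e_1,\ldots,e_{2n}$ be a basis of $\R^{2n}$, and let $P$ be a function whose support has diameter at most $D$. Suppose that the translates $P_\kappa=P(\cdot-\sum\kappa_ie_i)$, for $\kappa$ in a rectangular block of $\Z^{2n}$, have disjoint supports. If $\sum h_\kappa=\sum h'_\kappa$, then the time-one maps of $\sum h_\kappa P_\kappa$ and $\sum h'_\kappa P_\kappa$ are joined by a path of length at most $D\sum|e_i|$ and size at most $(4n+1)D$, supported in the convex hull of the supports.
\item[(iii)] Let $c$ and $s$ be generated by Hamiltonians supported in $\Omega$. If $c$ fixes $s(A)$ pointwise, then $c'=cs^{-1}c^{-1}s$ agrees with $c$ on $A$, and $\|c'\|_\Omega\leq2\|s\|_\Omega$.
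\item[(iv)] Let $A$ be compact and $\|\phi\|_A<a$. By cutting a path into pieces, write $\phi=\phi_m\cdots\phi_1$ with $\|\phi_i\|_A<a/m$. If $c_1,\ldots,c_m$ are symplectomorphisms and the sets $c_i(A)$ are disjoint, then
\[ \phi'=(c_m\phi_mc_m^{-1})\cdots(c_1\phi_1c_1^{-1})\qquad\text{obeys}\qquad\|\phi'\|_{\cup c_i(A)}<a/m.\]
Moving one $c_i$ along a Hamiltonian isotopy of length $b$, not necessarily compactly supported, moves this product along a path of length at most $2b$.
\end{itemize}
\end{lemma}

\begin{proof}
If $K_s$ generates $c_s$ then $K_s-K_s\circ(c_s\phi c_s^{-1})^{-1}$ generates $c_s\phi c_s^{-1}$. This proves the last sentence of (iv), and taking $K$ to be (locally) linear proves (i). For the rest of (iv), add the disjointly supported Hamiltonians of the factors, each bounded by less than $a/m$. Part (iii) is immediate.

For (ii), since the block is connected we can write $h'_\kappa-h_\kappa=\sum_i(g^i_{\kappa-\mathbf{1}_i}-g^i_\kappa)$, where $\mathbf{1}_i$ is the $i$th unit vector and $g^i_\kappa=0$ unless both $\kappa$ and $\kappa+\mathbf{1}_i$ lie in the block. Let $\theta_{i,s}$ be the time-one map of $\sum_\kappa g^i_\kappa P_\kappa(\cdot-se_i)$. Composing the time-one map of $\sum h_\kappa P_\kappa$ with $\prod_i\theta_{i,s}\theta_{i,0}^{-1}$ gives the required path, by (i).
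\end{proof}

To apply (iv) we need many disjoint copies of a set. We get them from copies that have only double intersections, by displacing a small square in an extra factor at each crossing. This way of removing crossings comes from symplectic folding \cite{LM1} and from Guth's embeddings of polydisks \cite{Gu}.

\begin{dfn}
A subset of $\R^2$ is \textbf{$\delta$-sparse} if it is a translate of a finite union of squares $\delta([0,1]^2+6\kappa)$ with $\kappa\in\Z^2$.
\end{dfn}

\begin{lemma}\label{cross}
Let $E$ be $\R^{2j}$, or $T^2$ with $j=1$. Let $S_1,\ldots,S_m\subset E$ be compact sets such that no closed ball of radius $6\delta$ meets three of them, and let $\D\subset\R^2$ be $\delta$-sparse. Then there are autonomous Hamiltonians $K_i$ on $E\times\R^2$ such that the sets $\phi^1_{K_i}(S_i\times\D)$ are pairwise disjoint. They are supported in the product of the closed $6\delta$-neighborhoods of $\cup S_i$ and of $\D$, and for an absolute constant $C$ they obey
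\[ |K_i|\leq C\delta^2,\qquad|dK_i|\leq C\delta,\qquad|D^2K_i|\leq Cj.\]
\end{lemma}

\begin{proof}
Rescale so that $\delta=1$. Start with the $1$-Lipschitz function of the distance to $\cup_{l<i}S_l$ that equals $2$ up to distance $3$ and vanishes from distance $5$ on. Convolve it with a mollifier supported in the unit ball whose gradient has $L^1$ norm at most $Cj$, for instance a smoothing of a normalized indicator function. We obtain a $1$-Lipschitz function $u_i\co E\to[0,2]$ with $|D^2u_i|\leq Cj$ that equals $2$ up to distance $2$ and vanishes from distance $6$ on. (We take $u_1=0$.) Let $G$ be a sum of translates of one fixed function on $\R^2$, such that $|G|\leq1$ on $\D$ and $\phi_G^s(x)=x+(s,0)$ for $x\in\D$ and $0\leq s\leq2$. Put $K_i(y,x)=u_i(y)G(x)$, so that
\[ \phi^1_{K_i}(y,x)=\left(\phi_{u_i}^{G(x)}(y),\,x+(u_i(y),0)\right)\qquad\text{for }x\in\D.\]
Suppose that $(y,x)\in S_i\times\D$ and $(y',x')\in S_l\times\D$ have the same image, with $l<i$. Then $|y-y'|\leq2$, so $u_i(y)=2$. The ball of radius $6$ about $y'$ meets $S_i$ and $S_l$ and hence none of the other sets, so $u_l(y')=0$. Thus $x+(2,0)=x'$, which is impossible in a $1$-sparse set.
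\end{proof}

The simplest sets to which this applies are as follows. Let $\Gamma$ be the square grid of mesh $\ell$ in $\R^2$ or $T^2$, let $\Gamma^\delta$ be its closed $\delta$-neighborhood, and suppose $15m\delta\leq\ell$. Then no ball of radius $6\delta$ meets three of the sets
\begin{equation}\label{grids} \Gamma^\delta+15i\delta(1,1),\qquad i=1,\ldots,m,\end{equation}
since otherwise two of the translated grids would contain parallel lines at distance at most $14\delta$.

\begin{cor}\label{dust}
Let $E$ be $\R^2$ or $T^2$, let $15m\delta\leq\ell$, and let $\D$ be $\delta$-sparse. Suppose that $\phi$ is joined to the identity by a path of length less than $a$ and size at most $D$ (with $D<\frac14$ if $E=T^2$), whose Hamiltonian is supported in $\D\times\R^{2k}\times\Gamma^\delta\subset\R^2\times\R^{2k}\times E$. Then $\phi$ is also joined to the identity by a path with
\[ \text{length}\leq \frac am+Cm^2\delta(D+\delta),\qquad\text{size}\leq Cm(D+\delta),\]
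supported within distance $Cm\delta$ of the original support. Here $C$ is absolute.
\end{cor}

\begin{proof}
Factor $\phi$ as in Lemma \ref{basic}(iv); the factors have size at most $2D$. Conjugate the $i$th factor first by the translation in (\ref{grids}) and then by the flow that Lemma \ref{cross} provides for compact pieces of the sets (\ref{grids}). The estimates follow from Lemma \ref{basic}(i) and (iv).
\end{proof}

\section{Hamiltonian loops and coisotropic reduction}

Let $X=T^{2n}\times T^2$, with coordinates $(x,t,\rho)$ and symplectic form $\omega=\omega_x+dt\wedge d\rho$, where $\omega_x$ is the standard form on $T^{2n}$. Our main result is the following.

\begin{theorem}\label{main}
For all sufficiently large $n$ there is a homeomorphism $h$ of $X$ with these properties.
\begin{itemize}
\item[(i)] $h$ is not a symplectic homeomorphism. Moreover the open set $U=\{|\rho|<\frac1{10}\}$ is not symplectomorphic to $h(U)$.
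\item[(ii)] There is a symplectic homeomorphism $\psi$ of $X\times T^2$ that equals $h\times\id$ outside $X\times B(\frac14)$.
\item[(iii)] $X$ is the union of two $h$-invariant open sets, on each of which $h$ restricts to a symplectic homeomorphism.
\end{itemize}
\end{theorem}

This answers the question of \cite{HLS2} in every codimension:

\begin{cor}\label{red}
Let $n$ be as above, let $k\geq1$, and let $\Sigma=S^1\times\{\frac12\}\subset T^2$. There is a symplectic homeomorphism of the torus $X\times(T^2)^k$ that preserves the coisotropic subtorus $N=X\times\Sigma^k$ and whose reduction is not a symplectic homeomorphism. It takes the coisotropic submanifold $U\times\Sigma^k$ to a smooth coisotropic submanifold, and the reduced spaces of these two are not symplectomorphic.
\end{cor}

\begin{cor}\label{stab}
The map $h\times\id$ is a symplectic homeomorphism of $X\times\R^2$, although $h$ is not a symplectic homeomorphism of $X$.
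\end{cor}

\begin{proof}[Proof of Corollaries \ref{red} and \ref{stab}, assuming Theorem \ref{main}]
The leaves of $N$ are the sets $\{z\}\times\Sigma^k$, and $\psi\times\id$ restricts to $N$ as $h\times\id$. So Corollary \ref{red} follows from (i).

For Corollary \ref{stab}, lift $\psi$ and its smooth approximations to $X\times\R^2$. The lift can be chosen to equal $h\times\id$ over the strip $\R\times(\frac14,\frac34)$. Any disk in $\R^2$ can be moved into this strip by an affine area-preserving map. So the lift has conjugates by symplectic diffeomorphisms that agree with $h\times\id$ on any given compact set, and a diagonal argument finishes the proof.
\end{proof}

\begin{remark}
Some authors, for instance in \cite{BO}, ask only that a symplectic homeomorphism be \emph{locally} a limit of symplectic embeddings. By (i) and (iii) the two definitions are not equivalent. The last sentence of Corollary \ref{red} holds under either one. We do not decide whether every reduction is symplectic in the local sense.
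\end{remark}

The construction of $h$ depends on the following estimate, which is proved in Section \ref{thin}.

\begin{prop}\label{hofer}
For all sufficiently large $n$ there is $\gamma\in(0,1)$ with the following property. For every $a>0$ there is $C$ such that, if $0<r\leq1$ and $\phi$ is a Hamiltonian diffeomorphism of $\R^{2n}$ with $\Cal(\phi)=0$ and $\|\phi\|_{[0,r]^{2n}}\leq ar^{-2n}$, then
\[ \|\phi\|_{B(Cr^\gamma)}\leq Cr^\gamma.\]
\end{prop}

Some restriction on the dimension is needed. In the plane, the loop that we are about to build would contradict the extension of the Calabi homomorphism obtained in \cite{CGHMSS}. The lower bound on $n$ given by our proof is enormous, and we have not tried to improve it.

Fix a large $n$, and let $\gamma$ serve for both $\R^{2n}$ and $\R^{2n+2}$. Choose nonnegative functions $P$ and $P'$ of integral $1$, compactly supported in $(0,1)^{2n}$ and $(0,1)^{2n+2}$. Let $\tau_k$ and $\tau'_k$ be the time-one maps of
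\[ 2^{2nk}P(2^k\,\cdot)\qquad\text{and}\qquad2^{(2n+2)k}P'(2^k\,\cdot).\]
All of these have Calabi invariant $1$. Applying Proposition \ref{hofer} to $\tau_{k+1}\tau_k^{-1}$ and $\tau'_{k+1}(\tau'_k)^{-1}$ gives:
\begin{equation}\label{chain}
\parbox{0.82\textwidth}{$\tau_k$ is joined to $\tau_{k+1}$, and $\tau'_k$ to $\tau'_{k+1}$, by a path of length at most $C2^{-\gamma k}$ supported in $B(C2^{-\gamma k})$.}
\end{equation}
For large $k$ we regard $\tau'_k$ and the paths joining them as living on $\R^{2n}\times T^2$. The next lemma is what allows the two loops to cancel.

\begin{lemma}\label{cancel}
Given $\ep>0$, for all sufficiently large $k$ there is a path from $\tau_k\times\id_{T^2}$ to $\tau'_k$, supported in $(-\frac12,\frac12)^{2n}\times T^2$, whose length and size are less than $\ep$.
\end{lemma}

\begin{proof}
We choose, in this order, a small number $r=2^{-j}$, a large integer $m$, a small number $\ell$ with $1/\ell\in\Z$, and a small number $\delta=2^{-k}$. The constants $C$ below are independent of all four. The path has four stages.

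First let $H$ be the average of the translates of $\delta^{-2n}P(\cdot/\delta)$ by the vectors $6\delta\kappa$, where $0\leq\kappa_i<\lfloor1/(24\delta)\rfloor$. It is supported in $(0,\frac14)^{2n}$ and obeys $\int H=1$ and $H\leq C$. By Lemma \ref{basic}(ii), $\tau_k\times\id$ is joined to $\phi_H^1\times\id$ by a path of length and size at most $C\delta$.

Next let $\Gamma\subset T^2$ be the grid of mesh $\ell$. Let $\chi\co T^2\to[0,1]$ be $\ell$-periodic, equal to $0$ near $\Gamma$ and to $1$ outside $\Gamma^\delta$. The functions $H\chi$ and $H(1-\chi)$ on $\R^{2n}\times T^2$ Poisson commute, so
\[ \phi^1_H\times\id=\phi^1_{H\chi}\,\phi^1_{H(1-\chi)}.\]
Both flows preserve each product of a $\delta$-cube with an $\ell$-square, so they have size at most $C\ell$. Corollary \ref{dust} applies to the second factor. Hence $\phi^1_H\times\id$ is joined to $\phi^1_{H\chi}$ by a path of length at most $C/m+Cm^2\delta$ and size at most $Cm\ell$.

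The function $H\chi$ is a sum of disjointly supported lattice translates of one bump function. Let $F$ be the sum of those translates that are supported in $[0,r]^{2n+2}$, multiplied by a constant so that $\int F=1$. Then $F\leq Cr^{-2n-2}$. By Lemma \ref{basic}(ii), $\phi^1_{H\chi}$ is joined to $\phi_F^{s}$, where $s=\int\chi\geq1-4\delta/\ell$, by a path of length and size at most $C\ell$. We continue along the flow of $F$ to $\phi_F^1$; this has length at most $Cr^{-2n-2}\delta/\ell$ and size at most $C\ell$.

Finally, Proposition \ref{hofer} joins $\phi_F^1$ to $\tau'_j$, and (\ref{chain}) joins $\tau'_j$ to $\tau'_k$, with total length and size at most $Cr^\gamma$. With the parameters chosen in the stated order, all of these bounds are as small as we wish.
\end{proof}

\begin{proof}[Proof of parts (ii) and (iii) of Theorem \ref{main}]
If a path $\{\phi_t\}$ is generated by $H$, its \emph{suspension}
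\begin{equation}\label{susp} (y,t,\rho)\mapsto\left(\phi_t(y),\,t,\,\rho+H_t(\phi_t(y))\right)\end{equation}
is a symplectic diffeomorphism, with inverse $(y,t,\rho)\mapsto(\phi_t^{-1}(y),t,\rho-H_t(y))$.

Choose $k_0$ so that for $k\geq k_0$ the maps $\tau_k,\tau'_k$ and the paths in (\ref{chain}) are supported in $B(\frac14)$. Choose times $0<t_{k_0}<t_{k_0+1}<\cdots$ converging to $\frac12$, with $t_{k+1}-t_k$ proportional to $k^{-2}$. Define $g_t$ to follow the flow that defines $\tau_{k_0}$ during $[0,t_{k_0}]$, to follow the path (\ref{chain}) from $\tau_k$ to $\tau_{k+1}$ during $[t_k,t_{k+1}]$, and to be the identity for $\frac12\leq t\leq1$. Parametrize each piece so that it is stationary near its ends and so that the Hamiltonian $G$ obeys $|G_t|\leq Ck^22^{-\gamma k}$ on $[t_k,t_{k+1}]$. Put $G_t=0$ for $t\geq\frac12$.

Then $\{g_t\}$ is a continuous loop of homeomorphisms supported in $B(\frac14)$, and $G$ is continuous. Since every $\tau_k$ has Calabi invariant $1$,
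\begin{equation}\label{mean} \int_0^1\int G_t\,d\!\vol\,dt=1.\end{equation}
Let $h$ be the homeomorphism of $X$ that (\ref{susp}) associates to $g$ and $G$. In the same way the $\tau'_k$ give a loop $\{g'_t\}$ on $T^{2n}\times T^2$ and a homeomorphism $h'$ of $X\times T^2$ supported in $X\times B(\frac14)$. We put
\[ \psi=(h')^{-1}\circ(h\times\id).\]

Consider the smooth path that equals $g_t\times\id$ for $t\leq t_k$, is constant on $[t_k,\frac12]$, and during $[\frac12,1]$ follows a path from $\tau_k\times\id$ to $\tau'_k$ that is stationary near its ends. By Lemma \ref{cancel} this last piece can be chosen so that its size and the maximum of the absolute value of its Hamiltonian tend to $0$ as $k\to\infty$. So the suspensions $A_k$ of these paths, defined for $0\leq t\leq1$, converge uniformly to $h\times\id$. Likewise let $A'_k$ be the suspension of $t\mapsto g'_{\min(t,t_k)}$; then $(A'_k)^{-1}$ converges uniformly to $(h')^{-1}$. Both paths run from the identity to $\tau'_k$, so $(A'_k)^{-1}A_k$ is the identity near $t=0$ and near $t=1$. It is therefore a symplectic diffeomorphism of $X\times T^2$, and it converges uniformly to $\psi$. This proves (ii).

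For (iii), $h$ is the identity on $\{\frac12<t<1\}$. On $\{-\frac14<t<\frac34\}$ it is the uniform limit of the suspensions of $t\mapsto g_{\min(t,t_k)}$, where $g_t=\id$ for $t\leq0$.
\end{proof}

\begin{proof}[Proof of part (i) of Theorem \ref{main}]
The only rigidity theorem that we need is Gromov's \cite{Gr}: a compact exact Lagrangian submanifold of the cotangent bundle of a closed manifold meets the zero section. We use it in the manner of \cite{Si1}.

Work in the cover $\tilde X=T^{2n}\times S^1\times\R$ of $X$, where $h(U)$ is identified with
\[ V=\left\{(x,t,\rho):|\rho-G_t(x)|<\tfrac1{10}\right\}.\]
We will show that no symplectic embedding $\Phi\co V\to\{|\rho|<\frac15\}$ induces an isomorphism on $H_1$. This rules out a symplectomorphism from $h(U)$ to $U$. It also shows that $h$ is not a limit of symplectic diffeomorphisms $h_j$, since $h_j^{-1}|_{h(U)}$ would be such an embedding for large $j$.

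Suppose that $\Phi$ exists. The automorphism that it induces on $H_1=\Z^{2n}\oplus\Z$ preserves the alternating form $[\omega]$, whose kernel is $0\oplus\Z$. So it has the form $(x,t)\mapsto(Ax,\pm t+b\cdot x)$ with $A\in\mathrm{Sp}(2n,\Z)$ and $b\in\Z^{2n}$. Every such automorphism is induced by a symplectomorphism of $\tilde X$ that preserves $|\rho|$: use $A\times\id$, the map $(x,t,\rho)\mapsto(x,-t,-\rho)$, and the time-one maps of the functions $\rho\,(b\cdot x)$ on the universal cover, which descend to $\tilde X$. Since $\tilde X$ is aspherical, we may therefore assume that there is a smooth homotopy $F\co[0,1]\times V\to\tilde X$ from the inclusion to $\Phi$.

Write $F^*\omega=\mathrm{pr}^*\omega+d\eta$, where $\mathrm{pr}$ is the projection to $V$ and $\eta$ vanishes on $\{0\}\times V$. The restriction $\alpha$ of $\eta$ to $\{1\}\times V$ is closed. Let $f$ be its period on the class of the $t$-circle. We estimate $f$ in two ways.

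Let $S\subset V$ be the graph of a smooth function within $\frac1{10}$ of $G$, oriented by $dt\wedge\omega_x^n$, and put $\hgt(S)=\frac1{n!}\int_S\rho\,dt\wedge\omega_x^n$. We have
\[ F^*\omega^{n+1}-\mathrm{pr}^*\omega^{n+1}=d\Big(\eta\wedge\sum_{i=0}^nF^*\omega^i\wedge\mathrm{pr}^*\omega^{n-i}\Big),\]
and also $\omega^{n+1}=-(n+1)\,d(\rho\,dt\wedge\omega_x^n)$. Two applications of Stokes' theorem give
\[ (n+1)!\,f=(n+1)\int_S\alpha\wedge\omega^n=\int_{[0,1]\times S}F^*\omega^{n+1}=(n+1)!\left(\hgt(S)-\hgt(\Phi(S))\right).\]
By (\ref{mean}), $\hgt(S)>\frac9{10}$. The embedded hypersurface $\Phi(S)$ is homologous to $\{\rho=\frac15\}$ and lies below it, and $\frac15-\hgt(\Phi(S))$ is the volume of the region between them. Hence $f>\frac7{10}$.

On the other hand, there is an affine Lagrangian subtorus $\Lambda_0\subset T^{2n}$ disjoint from $B(\frac14)$, and then $\Lambda=\Lambda_0\times S^1\times\{0\}$ lies in $V$. The cover of $\tilde X$ corresponding to $\pi_1(\Lambda)$ is $T^*\Lambda=\Lambda\times\R^{n+1}$, and $\rho$ is the last fiber coordinate. Lifting $F|_{[0,1]\times\Lambda}$ gives a homotopy from the zero section to an embedded Lagrangian torus $\Lambda'$ on which $|\rho|<\frac15$. Let $\xi\in\R^{n+1}$ be the vector of periods of the Liouville form on $\Lambda'$. By Stokes' theorem its last coordinate is $-f$. The translate of $\Lambda'$ by $-\xi$ is exact, so by Gromov's theorem $\Lambda'$ meets $\Lambda\times\{\xi\}$. Hence $|f|<\frac15$, a contradiction.
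\end{proof}

\section{Thin sets and the Hofer norm}\label{thin}

It remains to prove Proposition \ref{hofer}. Lemma \ref{basic}(iv) divides the Hofer norm by $m$, but ordinarily it multiplies the volume of the region in use by at least $m$, and this just fails to give the proposition. We will do better by first confining the Hamiltonian to the walls of a fine cubical grid, and then moving those walls into a box of smaller volume.

Let $d=n-1$ and $Q=[0,1]^{2d}$, and write points of $\R^{2d}$ as $y=(y_1,\ldots,y_d)$ with $y_i\in\R^2$. Let $\Gamma_k\subset[0,1]^2$ be the union of the boundaries of the dyadic squares of side $2^{-k}$, and let
\[ W_k=\{y\in Q:y_i\in\Gamma_k\text{ for some }i\}.\]

\begin{prop}\label{compress}
For all sufficiently large $d$ there are a positive integer $L$, a coordinate box $\B'\subset\R^{2d+2}$ of volume less than $L/2$, and a constant $C$ with the following property. Let $Z=[0,1]\times[0,L]$. For every $K$ and every compact $W\subset W_K\cap\inte Q$ there is a Hamiltonian diffeomorphism $c$ such that
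\[ c(W\times Z)\subset\inte\B'\qquad\text{and}\qquad\|c\|_{B(C)}\leq C.\]
\end{prop}

It is essential that $\B'$ and $C$ do not depend on $K$. We prove the proposition last, after deducing Proposition \ref{hofer} from it. Let $\B=Q\times Z$, which has volume $L$, and let $r\B$ be its dilation about its center.

\begin{lemma}\label{step}
There are constants $\lambda>1$ and $C$ such that, whenever $\|\phi\|_{\inte\B}<a$ and $|\Cal(\phi)|\leq1$, there is $\phi_1$ with
\[ \|\phi_1\|_{\inte\lambda\B}<\frac a{2\lambda^{2n}},\qquad|\Cal(\phi_1)|\leq1,\qquad\|\phi\phi_1^{-1}\|_{C\B}\leq C.\]
\end{lemma}

\begin{proof}
Since $\vol\B'<\frac12\vol\B$, we can fix $\lambda$ so large that $\lambda\B$ contains at least $2\lambda^{2n}$ disjoint translates of $\B'$.

Let $\phi=\phi_H^1$, where $H$ is supported in $\inte\B$ and has length less than $a$. Choose a negative power $\ell$ of $2$ such that each $H_t$ varies by less than $1$ on each cube of the $\ell$-grid in $\B$, and vanishes on the cubes that meet $\partial\B$. Let $\delta=2^{-K}\leq\ell$ be small, depending on $a$ and $\ell$ as specified below. Apply Proposition \ref{compress} to $W=W_K\cap[\ell,1-\ell]^{2d}$ to obtain $c$. Then choose $\eta<\delta/(10n)$ so small that the product $A$ of the closed $\eta$-neighborhood of $W$ with $Z$ obeys
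\[ c(A)\subset\inte\B',\qquad\vol(A)\leq1/a.\]

Divide $\B$ into \emph{cells}, each the product of a $\delta$-cube in $Q$ and an $\ell$-square in $Z$. Let $\chi(y)$ be a $\delta$-periodic function with values in $[0,1]$ that vanishes within $\eta/2$ of the faces of the cubes and equals $1$ at distance at least $\eta$ from them. Define an $\ell$-periodic function $\chi'$ on $Z$ in the same way. Let $\pi\co\B\to\B$ be a smooth map acting on each coordinate separately, which preserves each closed interval of the subdivision and is constant on the part of that interval at distance at least $\eta/3$ from its ends. Put $\tilde H_t=H_t\circ\pi$. This has length less than $a$, and $|\tilde H-H|<1$, so
\begin{equation}\label{approx} \|\phi(\phi^1_{\tilde H})^{-1}\|_\B\leq1.\end{equation}
We split $\tilde H$ as
\[ \tilde H=\chi\chi'\tilde H+\chi(1-\chi')\tilde H+(1-\chi)\tilde H.\]

Near the support of $\chi\chi'$ each $\tilde H_t$ is locally constant. So the first term, at any time, Poisson commutes with the second at any time, and $\phi^1_{\chi\tilde H}=\tau\theta$, where $\tau$ and $\theta$ are the time-one maps of the first two terms. Moreover $\tau$ is the time-one map of an autonomous Hamiltonian $\sum h_\kappa P_\kappa$, where $P_\kappa$ is the restriction of $\chi\chi'$ to the cell $\kappa$.

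Near the support of $\chi$ each $\tilde H_t$ is locally independent of $y$. So the flow of $\chi\tilde H$ preserves $\chi$, as well as the product of each $\delta$-cube with $Z$. The map $\phi'=(\tau\theta)^{-1}\phi^1_{\tilde H}$ is generated by $((1-\chi)\tilde H_t)\circ\phi^t_{\chi\tilde H}$, which is therefore supported in $A$. Thus
\[ \phi^1_{\tilde H}=\tau\theta\phi',\qquad\|\phi'\|_A<a,\qquad|\Cal(\phi')|\leq1.\]

Sort the $\delta$-squares of the $y_1$-plane into $36$ sparse sets. This writes $\theta$ as a product of $36$ disjointly supported maps, to each of which Corollary \ref{dust} applies with $D=\mathrm{diam}\,\B$. Taking $m>72a$ and then $\delta$ small, independently of $\eta$, we obtain $\|\theta\|_{2\B}\leq1$.

Together with (\ref{approx}), these bounds show that $|\Cal(\tau)|$ is at most a constant depending only on $\B$. Since $\int_\B\chi\chi'\geq\frac12\vol\B$, the average of the $h_\kappa$ is bounded in the same way. Lemma \ref{basic}(ii) lets us replace every $h_\kappa$ by this average at bounded cost, so $\|\tau\|_\B\leq C$. Hence $\|\phi(\phi')^{-1}\|_{2\B}\leq C$.

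Finally apply Lemma \ref{basic}(iv) to $\phi'$ with $c_i=s_ic$, where the $s_i$ are fixed compactly supported Hamiltonian diffeomorphisms that take $\B'$ to its disjoint translates in $\lambda\B$. The resulting map $\phi_1$ obeys the first of the required inequalities and has the same Calabi invariant as $\phi'$. Also $\|\phi'\phi_1^{-1}\|_{C\B}\leq2\sum\|c_i\|_{C\B}$, which is bounded by a constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hofer}, assuming Proposition \ref{compress}]
Suppose first that $\Cal(\phi)=0$ and $\|\phi\|_{\inte\B}<T$, where $T\geq1$. Applying Lemma \ref{step} repeatedly at the scales $1,\lambda,\lambda^2,\ldots$ gives maps $\phi_0=\phi,\phi_1,\phi_2,\ldots$ with
\begin{gather*}
\|\phi_k\|_{\inte\lambda^k\B}<(2\lambda^{2n})^{-k}T,\qquad|\Cal(\phi_k)|\leq\lambda^{(2n+2)k},\\
\|\phi_k\phi_{k+1}^{-1}\|_{C\lambda^k\B}\leq C\lambda^{2k}.
\end{gather*}
Stop at the least $k$ with $(2\lambda^{2n+2})^k\geq T$. Then $\phi_k$ has norm at most $\lambda^{2k}$, and $\lambda^k\leq\lambda T^\beta$, where
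\[ \beta=\frac{\log\lambda}{\log(2\lambda^{2n+2})}<\frac1{2n+2}.\]
Summing, we find that $\|\phi\|_{CT^\beta\B}\leq CT^{2\beta}$ for a new constant $C$.

Now let $\phi$ be as in Proposition \ref{hofer}. A dilation by $1/(2r)$ and a translation move $[0,r]^{2n}$ into $\inte\B$, and the above applies with $T=(a+1)r^{-2n-2}$. Undoing the dilation gives the result with $\gamma=1-(2n+2)\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compress}]
Let $\Omega=(-400,400)^{2d}$ and $m=100\vol(\Omega)$. The plan is to write a function equal to $1$ on $W$ as a sum of commuting pieces, each of which has $m$ copies in $\Omega$, with all of the copies disjoint. We then deform the region under its graph.

\smallskip
\emph{Step 1: Models.} Let $b_0=\lceil\log_2(30m)\rceil$. The dyadic squares of side $2^{-b}$ in $[0,1]^2$ fall into at most $36$ classes according to their position modulo $6$. The union of a class is $2^{-b}$-sparse, and we call it a \emph{$b$-class}. A \emph{model} is a set of one of the forms
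\begin{align*}
\text{(I)}\quad&\{y\in Q:y_i\in\D,\ y_l\in\Gamma_{b+1}\text{ for all }l\neq i\},&&0\leq b<b_0,\ \D\text{ a $b$-class};\\
\text{(II)}\quad&\{y\in Q:y_i\in\D,\ y_l\in\Gamma_1\},&&l\neq i,\ \D\text{ a $b_0$-class}.
\end{align*}
Since $b_0=O(d)$, the number $\nu$ of models is $O(d^2)$. We claim that for large $d$ each model $A$ admits Hamiltonian diffeomorphisms $c_{A,1},\ldots,c_{A,m}$, generated in $(-10,10)^{2d}$, such that the sets $c_{A,p}(A)$ are disjoint and each $c_{A,p}|_Q$ has Lipschitz constant $e^{O(d)}$.

In both cases $c_{A,p}$ is a translation followed by a time-one map from Lemma \ref{cross}, with the Hamiltonians cut off in a way that does not affect $Q$. The Lipschitz bound then follows from the bound on $D^2K_p$. So we only need $m$ translates that satisfy the hypothesis of Lemma \ref{cross}. For type (II) they are given by (\ref{grids}), with $\ell=\frac12$ and $\delta=2^{-b_0}$.

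For type (I), put $j=d-1$, $\delta=2^{-b}$ and $R=10^{42}$. We use the Gilbert--Varshamov argument on the words in $\{0,\ldots,R-1\}^{2j}$. At most $4^jR^{2j-j/6}$ words agree with a given word in more than $j/6$ places. Choosing greedily, we therefore find at least $(R^{1/6}/4)^j$ words, any two of which agree in at most $j/6$ places. For large $d$ this number exceeds $m$. For $m$ of these words $w$, take the translate of $(\Gamma_{b+1})^j\subset\R^{2j}$ by $\frac\delta{2R}w$.

Suppose we are given one point in each of three of these translates. In each of the $j$ planes, each point has a coordinate that is congruent modulo $\delta/2$ to the same coordinate of its translation vector, and two of the three points use the same coordinate. So some pair of points shares at least $j/3$ such coordinates. In at least $j/6$ of them the two words differ, and there the two points differ by at least $\delta/(2R)$. Their distance is thus at least $\frac\delta{2R}\sqrt{j/6}$, which exceeds $12\delta$ for large $d$. This proves the claim.

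Let $\hat A=\cup_pc_{A,p}(A)$. Each model lies in at most $2^{b_0+2}$ slices of $Q$ by coordinate hyperplanes. By the Lipschitz bound there is therefore a number $J\geq1$ with $\log J=O(d^2)$ such that
\begin{equation}\label{cover}
\parbox{0.82\textwidth}{for every $e\geq0$, each $\hat A$ is covered by at most $J2^{(2d-1)e}$ sets of diameter at most $2^{-e}$.}
\end{equation}
We fix $d$ large enough for the claim and for the inequality $\nu(\log_2J+3)<2^{2d}$. From now on constants may depend on $d$, but not on $K$ or $W$.

\smallskip
\emph{Step 2: Placing the copies.} A \emph{site of level $k$} is a cube
\[ 2^{-k}\left([-10,10]^{2d}+120\kappa\right),\qquad\kappa\in\{0,\ldots,2^{k+1}-1\}^{2d}.\]
Consider pairs $(q,A)$, where $q\subset Q$ is a dyadic cube of side $2^{-k}$ with $k<K$, and $A$ is a model. To each pair we assign a site of level $k$ and place the rescaled copy of $\hat A$ in it, in such a way that all of the placed sets are disjoint.

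We do this by induction on $k$. For $e\geq1$, a set placed at level $k-e$ meets at most $2^{2de}$ sites of level $k$, since its own site does. By (\ref{cover}) it also meets at most $J2^{(2d-1)e}$ of them. There are $\nu2^{2d(k-e)}$ such sets. So the number of sites of level $k$ that meet a set placed earlier is at most
\[ \nu2^{2dk}\sum_{e\geq1}\min(1,J2^{-e})\leq\nu2^{2dk}(\log_2J+2).\]
There are $2^{2d(k+1)}$ sites of level $k$ in all. By the choice of $d$, more than $\nu2^{2dk}$ remain, and we assign distinct ones to the pairs of level $k$.

Let $\alpha=(A,v)$ consist of a model and a vector $v\in\{0,\ldots,119\}^{2d}$. Say that a cube $q\subset Q$ has \emph{residue $v$} if $q=2^{-k}(Q+v+120\kappa)$ for some $\kappa\in\Z^{2d}$. We claim that for $1\leq p\leq m$ there is a map $c_{k,\alpha,p}$ with
\begin{equation}\label{cost} \|c_{k,\alpha,p}\|_\Omega\leq C2^{-k}\end{equation}
that acts on each cube $q$ of side $2^{-k}$ and residue $v$ as follows: it translates $q$ to the copy of $Q$ in the site assigned to $(q,A)$, and then applies the rescaled $c_{A,p}$.

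Indeed, a cut-off translation by $-2^{-k}v$ puts these cubes in standard position in distinct sites. The sites belong to the lattice of cubes $2^{-k}([-10,10]^{2d}+60\Z^{2d})$. A cube of this lattice that has been shifted by $30\cdot2^{-k}$ in one coordinate can move freely in all other coordinates without touching the rest. So, moving one cube at a time to a vacant site, we can carry the occupied sites to the assigned ones by a Hamiltonian diffeomorphism generated in $\Omega$ that acts on each by a translation. It fixes the translates of all sites by $60\cdot2^{-k}$ in the first coordinate. Lemma \ref{basic}(iii), with $s$ a cut-off of this last translation, replaces it by a map of norm at most $C2^{-k}$. Finally the rescaled copies of $c_{A,p}$ have disjoint supports, so their product has norm at most $C4^{-k}$. This proves (\ref{cost}).

Write $A_q$ for the rescaled copy of $A$ in $q$. By construction the compact sets $c_{k,\alpha,p}(A_q)$, for all $q$, $A$ and $p$, with $k$ and $v$ determined by $q$, are pairwise disjoint.

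\smallskip
\emph{Step 3: A commuting partition of unity.} Let $\eta>0$ be smaller than the distance from $W$ to $\partial Q$. By adding up cutoff functions for the dyadic squares, we find a smooth function $\mu\geq0$ supported in $(0,1)^2$ such that, for $0\leq k\leq K+b_0$,
\begin{itemize}
\item $\mu\leq k$ on $\Gamma_k$, and
\item $\mu\geq k+1$ at points of $[0,1]^2$ whose distance from $\Gamma_k$ is at least $\eta$.
\end{itemize}
The functions $\mu_i(y)=\mu(y_i)$ Poisson commute, and $1\leq\min_l\mu_l\leq K$ on $W$. The image of $W$ under $(\mu_1,\ldots,\mu_d)$ is covered by the following open subsets of $\R^d$, with $0\leq k<K$:
\begin{align*}
&\{\textstyle\min_l\mu_l>k,\ \ \mu_i>k+b,\ \ \max_l\mu_l<k+b+2\},&&0\leq b<b_0;\\
&\{\textstyle\min_{l'}\mu_{l'}>k,\ \ \mu_i>k+b_0,\ \ \mu_l<k+2\},&&l\neq i.
\end{align*}
To see this, choose $k$ and $b$ with $k<\min\mu_l\leq k+1$ and $k+b<\max\mu_l\leq k+b+1$, and use the first kind of set if $b<b_0$ and the second otherwise.

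Take nonnegative functions compactly supported in these sets, whose sum is at most $1$ and equals $1$ on the image of $W$, and pull them back to $\R^{2d}$. Each pullback vanishes near $W_k$ and near $\{y_i\in\Gamma_{k+b}\}$, where $b=b_0$ for the second kind. So it splits into smooth summands according to the residue of the cube $q$ of side $2^{-k}$ that contains $y$, and according to the rescaled $b$-class that contains $y_i$. We obtain nonnegative functions $T_{k,\alpha}$, indexed by $k$ and $\alpha=(A,v)$, whose sum is at most $1$ and equals $1$ on $W$. They Poisson commute, since locally each is a function of $\mu_1,\ldots,\mu_d$.

By the second property of $\mu$, the support of $T_{k,\alpha}$ lies within $\sqrt d\,\eta$ of the union of the sets $A_q$ with $q$ of side $2^{-k}$ and residue $v$. The maps of Step 2 do not depend on $\eta$. So for small $\eta$ the functions
\[ T_{k,\alpha,p}=T_{k,\alpha}\circ c_{k,\alpha,p}^{-1}\]
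have pairwise disjoint supports.

\smallskip
\emph{Step 4: Deforming the graph.} We now use the relation between Hamiltonian paths and regions under graphs, as in \cite{LM2}. Write $(t,\rho)$ for the coordinates on the plane containing $Z$. Fix nonnegative functions of $t$ with integral $1$: a function $\beta$ supported in $(-1,2)$ and equal to $\frac12$ on $[0,1]$; functions $\beta_{\alpha,p}$ supported in disjoint subintervals of $(2,3)$; and a function $\beta'\leq2$ supported in $(3,4)$. For $0\leq k\leq K$ let
\[ F_k=2L\Big(\beta\sum_{k'\geq k}\sum_\alpha T_{k',\alpha}+\frac{\beta'}m\sum_{k'<k}\sum_{\alpha,p}T_{k',\alpha,p}\Big).\]
Regard $F_k$ as a Hamiltonian on $\R^{2d}$ with time variable $t$, and call the map that it generates from $t=-1$ to $t=4$ its \emph{end}. We deform $F_k$ to $F_{k+1}$ in three moves.
\begin{enumerate}
\item Interpolate linearly from each $\beta T_{k,\alpha}$ to $\frac1m\sum_p\beta_{\alpha,p}T_{k,\alpha}$. The end does not change, since all of the functions used before time $3$ commute.
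\item Deform the coefficient of each $\beta_{\alpha,p}$ from $T_{k,\alpha}$ to $T_{k,\alpha,p}$, using a path to $c_{k,\alpha,p}$ given by (\ref{cost}). The end is a product of time-one maps, and a fixed number of its factors are being conjugated. So it moves along a path of length at most $C2^{-k}$, with $C$ independent of $L$.
\item Interpolate linearly from each $\beta_{\alpha,p}$ to $\beta'$. The end does not change, since the functions used after time $2$ have disjoint supports.
\end{enumerate}
Together these give a smooth homotopy from $F_0$ to $F_K$, parametrized by $s\in[0,1]$, through nonnegative Hamiltonians that are supported in $\Omega$ and bounded independently of $K$. The ends form a path whose length is bounded independently of $K$ and $L$. For each $s$, use the time interval $(4,5)$ to return along this path to the end of $F_0$. With a suitable parametrization the Hamiltonian that does so is bounded in absolute value by a constant $C_1$ independent of $K$ and $L$.

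We now have Hamiltonians $F^s$, compactly supported in $\Omega\times(-1,5)$, whose flows $\phi_{s,t}$ start at the identity and all end at the same map. They obey
\begin{equation}\label{bounds} F^0=F_0,\qquad-C_1\leq F^s\leq C_2,\qquad F^1\leq\frac{4L}m+C_1,\end{equation}
where $C_2$ depends on $L$ but not on $K$ or $W$.

By (\ref{susp}), the embeddings $e_s(y,t)=(\phi_{s,t}(y),t,F^s(\phi_{s,t}(y),t))$ of $\R^{2d+1}$ onto the graphs of the $F^s$ all pull back the symplectic form to the same form. They agree outside a compact subset of $\Omega\times(-1,5)$. So the restriction of $\omega(\cdot,\partial_se_s)$ to the graph of $F^s$ is closed, and is the differential of a function that is compactly supported over $\Omega\times(-1,5)$. Extend this function off the graph so that its differential along the graph is $\omega(\cdot,\partial_se_s)$, and cut it off near the graph. The resulting Hamiltonian isotopy is supported in the box
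\[ \mathcal{O}=\Omega\times(-1,5)\times(-C_1-1,C_2+1),\]
and its time-one map $c$ takes the graph of $F^0$ to the graph of $F^1$. It therefore takes $\mathcal{O}\cap\{\rho\leq F^0\}$ to $\mathcal{O}\cap\{\rho\leq F^1\}$.

Since $F^0=L$ on $W\times[0,1]$, the first of these sets contains $W\times Z$. By (\ref{bounds}) the second lies in the interior of
\[ \B'=\bar\Omega\times[-1,5]\times\left[-C_1-1,\ \frac{4L}m+C_1+1\right].\]
The volume of $\B'$ is $\frac{24}{100}L+12(C_1+1)\vol(\Omega)$, which is less than $L/2$ once $L$ is large. Fix such an $L$. Finally, Lemma \ref{basic}(iii), with $s$ a fixed map that displaces $\mathcal{O}$, replaces $c$ by a map that agrees with it on $\mathcal{O}$ and obeys $\|c\|_{B(C)}\leq C$. This completes the proof of Proposition \ref{compress}, and hence of Theorem \ref{main}.
\end{proof}

\end{document}
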